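\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}

\title{Optimal covering codes of fixed radius are asymptotically perfect\\ over every alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $q$-ary code of length $n$ and covering radius $R$ has at least $q^n/V_q(n,R)$ words, where $V_q(n,R)$ is the size of a Hamming ball. We prove that this bound is asymptotically exact. For every fixed $R$, the least covering density tends to $1$ as $n\to\infty$, through all lengths and uniformly in $q\ge2$. This was known for $R=1$ and prime powers $q$, and for $q=R=2$ along a sparse sequence of lengths. For $q=4$ and $R=2$ the best known limit was $9/8$, given by the quaternary Preparata codes. When $q$ is a power of $2$, we show that additive codes already reach density $1+o(1)$. In particular the binary length function satisfies $\ell_2(r,R)\sim(R!\,2^r)^{1/R}$, which answers Problem~40 in Green's list. The proof combines sums of symmetric rank-one matrices in characteristic $2$ with matchings in hypergraphs.
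\end{abstract}

\section{Introduction}

A set $C\subseteq\Z_q^n$ has covering radius at most $R$ if the Hamming balls of radius $R$ around its words fill the space. Denote the minimum size of such a set by $K_q(n,R)$, and the size of one ball by $V_q(n,R)=\sum_{i\le R}\binom ni(q-1)^i$. The \emph{covering density} of $C$ is $|C|V_q(n,R)/q^n$, so the least possible density is
\[
 \mu_q(n,R)=\frac{K_q(n,R)\,V_q(n,R)}{q^n}\ \ge1 .
\]
This inequality is the sphere bound. For binary linear codes one usually fixes the codimension $r$ and asks for the least length $\ell_2(r,R)$ at which covering radius $R$ is possible. The standard reference is~\cite{chll}.

It is an old conjecture that $\mu_2(n,R)\to1$ for each fixed $R$; see~\cite{ellis}. Kabatiansky and Panchenko~\cite{kp} proved $\mu_q(n,1)\to1$ for prime powers $q$. Struik~\cite{struik} built binary codes of radius $2$ whose density tends to $1$ along a sparse sequence of lengths. For general $R$, Krivelevich, Sudakov and Vu~\cite{ksv} showed that $\limsup_n\mu_q(n,R)=O(R\log R)$. For $q=4$ and $R=2$ the best known linear families have density about $1.504$~\cite{dgmp}. Maharaj~\cite{maharaj} recently proved that the quaternary Preparata codes, of length $2^m$ with $m$ odd, have Hamming covering radius $2$ and density tending to $9/8$. He asked whether $9/8$ can be improved.

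For binary linear codes, let $f(R)$ be the least limiting density of an infinite family with covering radius $R$. Green~\cite[Problem~40]{green} asks whether $f(R)\to\infty$. Hamming codes give $f(1)=1$. The current records for the next two radii are $f(2)\le2601/2048$ and $f(3)\le1.35935$, due to Wu~\cite{wu} and to Davydov, Marcugini, Pambianco and Wu~\cite{dmpw}.

\paragraph{Main results.} We determine the limiting density for every alphabet and every radius.

\begin{theorem}\label{thm:main}
For every fixed $R\ge1$,
\[
 \lim_{n\to\infty}\ \sup_{q\ge2}\ \mu_q(n,R)=1 .
\]
\end{theorem}

In characteristic $2$ the same density is reached by \emph{additive} codes, that is, by subgroups of $\F_q^n$.

\begin{theorem}\label{thm:additive}
Fix $q=2^s$ and $R\ge2$. As $r\to\infty$, the least length of an additive code over $\F_q$ with $2^r$ cosets and covering radius at most $R$ is
\[
 (1+o(1))\,\frac{(R!\,2^r)^{1/R}}{q-1}.
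\]
Equivalently, the covering density of the shortest such code tends to $1$.
\end{theorem}

Some special cases deserve mention.
\begin{itemize}
\item \textbf{Quaternary codes.} $K_4(n,2)=(2/9+o(1))\,4^n/n^2$. Thus the constant $9/8$ of~\cite{maharaj} can be replaced by $1$, and for all lengths. Additive codes also beat $9/8$.
\item \textbf{Binary codes.} $K_2(n,R)=(1+o(1))\,R!\,2^n/n^R$ for every $R$, which is the conjecture above.
\item \textbf{Linear codes.} $\ell_2(r,R)=(1+o(1))(R!\,2^r)^{1/R}$. Hence $f(R)=1$ for all $R$, and the answer to Green's question is no.
\item \textbf{Arbitrary alphabets.} The size $q$ need not be a prime power, and it may grow with $n$. As far as we know, this is new even for $R=1$.
\end{itemize}

Section~\ref{sec:matrices} proves two lemmas on symmetric matrices. Section~\ref{sec:additive} uses them to construct additive codes and proves Theorem~\ref{thm:additive}. Section~\ref{sec:alphabets} turns additive codes of large radius into codes of radius $R$, over any alphabet, that cover almost every word. Section~\ref{sec:density} covers the remaining words.

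Several ingredients come from earlier work. Proposition~\ref{prop:lists} was suggested by the nearly complete graphs of Alon, Moitra and Sudakov~\cite{ams} that decompose into induced matchings. What we need in addition is that the matchings be indexed by almost all the syndromes of a code. Replacing each coordinate by a block of coordinates is the idea of Davydov's concatenating constructions~\cite{davydov,dgmp}. Section~\ref{sec:alphabets} relies on the edge-colouring theorem of Pippenger and Spencer~\cite{ps}, in the form given by Kahn~\cite{kahn}. The recursion in Section~\ref{sec:density} is the one used in~\cite{ksv}.

\section{Symmetric matrices in characteristic \texorpdfstring{$2$}{2}}\label{sec:matrices}

In this section $R\ge2$ is fixed, $\K$ is a finite field of characteristic $2$ and order $\kappa$, and implied constants depend only on $R$. Let $\cS$ be the space of symmetric $R\times R$ matrices over $\K$. We regard a tuple $a=(a_1,\dots,a_R)$ of vectors in $\K^R$ as the matrix with these columns, and put
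\[
 S(a)=aa^\tr=\sum_i a_ia_i^\tr\in\cS .
\]
The tuple is \emph{affinely dependent} if $ac=0$ for some nonzero $c\in\K^R$ with $\sum_ic_i=0$. We use Albert's theorem~\cite{albert} that a symmetric matrix over $\K$ with a nonzero diagonal entry is congruent to a diagonal matrix. Every element of $\K$ is a square, so two such matrices of equal rank are congruent.

The construction exploits a gap between the next two lemmas. A random tuple is affinely dependent with probability $O(\kappa^{-2})$. A mixture of tuples with the same value of $S$ is affinely dependent with probability at least a constant times $\kappa^{-1}$.

\begin{lemma}\label{lem:uniform}
Let $a$ be a uniformly random tuple. Then $a$ is affinely dependent with probability $O(\kappa^{-2})$, and
\[
 \sum_{S\in\cS}\Bigl|\Pr\bigl(S(a)=S\bigr)-\frac1{|\cS|}\Bigr|=O(\kappa^{-2}).
\]
\end{lemma}

\begin{proof}
Up to scalars there are $O(\kappa^{R-2})$ nonzero vectors $c$ with $\sum c_i=0$. Each satisfies $ac=0$ with probability $\kappa^{-R}$. This proves the first statement.

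For $i=0,1$ let $\Omega_i\subseteq\cS$ consist of the matrices of corank $i$ with a nonzero diagonal entry. The law of $S(a)$ and the uniform law on $\cS$ are both invariant under congruence, so both are constant on each $\Omega_i$. It therefore suffices to show that both give mass $1-\kappa^{-1}+O(\kappa^{-2})$ to $\Omega_0$ and mass $\kappa^{-1}+O(\kappa^{-2})$ to $\Omega_1$.

Take a uniformly random matrix, either from $\cS$ or from all $R\times R$ matrices. Its kernel contains a given line with probability $\kappa^{-R}$, and a given plane with probability at most $\kappa^{-(2R-1)}$. So the expected numbers of lines and planes in the kernel are $\kappa^{-1}+O(\kappa^{-2})$ and $O(\kappa^{-3})$. A space of dimension at least $2$ has at most $\kappa+1$ times as many lines as planes. Hence the corank is $1$ with probability $\kappa^{-1}+O(\kappa^{-2})$, and is larger with probability $O(\kappa^{-3})$. A uniform element of $\cS$ has zero diagonal with probability $\kappa^{-R}$, so the uniform law has the required masses.

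The diagonal of $S(a)$ is the entrywise square of $\sum a_i$, so it too vanishes with probability $\kappa^{-R}$. If $a$ is invertible, so is $S(a)$. If the kernel of $a$ is spanned by $c\ne0$, then the image of $a^\tr$ is $c^\perp$, and $aa^\tr$ has corank $1$ unless $c\in c^\perp$. That exception means $(\sum c_i)^2=0$, so it occurs only when $a$ is affinely dependent. Hence the law of $S(a)$ also has the required masses.
\end{proof}

\begin{lemma}\label{lem:mix}
Let $S$ be an invertible matrix in the image of $a\mapsto S(a)$, and let $2\le t\le R$. Take $t$ independent tuples, each uniform on $\{a:S(a)=S\}$. Fix $R$ of their $tR$ places, at least one in each tuple. The vectors in these places are affinely dependent with probability at least $1/(R!\,\kappa)$.
\end{lemma}

\begin{proof}
Suppose that $aa^\tr=bb^\tr=S$. Then $o=a^{-1}b$ satisfies $o^\tr o=I$. Each column of $o$ has sum of squares $1$, and hence sum $1$. So the columns of $b$ lie in the affine hull of the basis $a$. All $tR$ vectors therefore lie in one affine hyperplane that misses $0$, and on this hyperplane linear dependence implies affine dependence.

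Let $a$ be a tuple with the fewest chosen places, say $j\le R/2$ of them. Its law is invariant under permutations, so we may assume that they hold $a_1,\dots,a_j$. Condition on the other chosen vectors $v_1,\dots,v_{R-j}$. For a $j$-subset $X$ of $\{1,\dots,R\}$ put
\[
 \Delta(X)=\det\bigl((a_i)_{i\in X},v_1,\dots,v_{R-j}\bigr).
\]
The order of the columns does not matter in characteristic $2$.

We claim that if $\Delta$ has a constant value $c$, then $c=0$. If $j=1$, the linear form $\det(\cdot,v_1,\dots,v_{R-1})$ equals $c$ on the affine hull of $a$, and this hull contains $v_1$. If $j\ge2$, then $j+2\le R$, so we can take a $(j-2)$-set and four further indices. The three-term Pl\"ucker relation for them reads $c^2+c^2+c^2=0$. This proves the claim.

It follows that there are $j$-sets $X,X'$, differing in one element, such that
\begin{equation}\label{eq:nonconst}
 \Delta(X)=0\quad\text{or}\quad\Delta(X)\ne\Delta(X').
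\end{equation}
From now on let $X=\{1,\dots,j\}$ and $X'=\{1,\dots,j-1,j+1\}$. We have shown that some permutation of $a$ satisfies~\eqref{eq:nonconst} for these two sets. So $a$ itself does with probability at least $1/R!$.

For $\tau\in\K$, add $\tau(a_j+a_{j+1})$ to both $a_j$ and $a_{j+1}$. This operation is an involution, and expanding shows that it preserves $a_ja_j^\tr+a_{j+1}a_{j+1}^\tr$. It therefore preserves the law of $a$. It changes $\Delta(X)$ into $\Delta(X)+\tau(\Delta(X)+\Delta(X'))$, which under~\eqref{eq:nonconst} vanishes for at least one $\tau$. Averaging over $\tau$ gives $\Pr(\Delta(X)=0)\ge1/(R!\,\kappa)$.
\end{proof}

\section{Additive codes and their covering radius}\label{sec:additive}

Fix $q=2^s$ and $R\ge2$. A \emph{syndrome map} is an additive map $\sigma:\F_q^n\to A$, where $A$ is a vector space over $\F_2$. It has the form $\sigma(x)=\sum_i\sigma_i(x_i)$ with additive maps $\sigma_i:\F_q\to A$. If every element of $A$ is the syndrome of a word of weight at most $R$, then $\ker\sigma$ has $|A|$ cosets and covering radius at most $R$. We identify a word $x$ with the set of pairs $\{(i,x_i):x_i\ne0\}$, so that unions and inclusions of words make sense.

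We first cover most syndromes a fixed large number $\Lambda$ of times, in such a way that the lists of representatives do not interfere with each other.

\begin{proposition}\label{prop:lists}
Let $0<\eps<1/2$. There is a power of two $\Lambda$ such that, for every large $r$, there are a syndrome map $\sigma:\F_q^{n_0}\to A_0$ with $\dim A_0=r$, a set $\cH\subseteq A_0$, and lists $\cL_h$ $(h\in\cH)$ with the following properties.
\begin{enumerate}
\item[(a)] $(n_0(q-1))^R/R!\le(1+\eps)\Lambda|A_0|$ and $|\cH|\ge(1-\eps)|A_0|$.
\item[(b)] $\cL_h$ consists of $\Lambda$ words of weight $R$ and syndrome $h$, with pairwise disjoint supports.
\item[(c)] If $Y_h$ denotes the union of the words in $\cL_h$, then no word of $\cL_h$ is contained in $Y_{h'}$ for $h'\ne h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a power of two $\Lambda\ge100\eps^{-3}$. Then fix a field $\K\supseteq\F_q$ whose order $\kappa$ is large in terms of $R,\eps,\Lambda$, and put $m=\lfloor\kappa^{3/2}\rfloor$. Let $A_1=\cS^m$ and $A_0=A_1\times A_2$, where $A_2$ is chosen so that $\dim A_0=r$. Let $n_0$ be the largest integer satisfying the first inequality in (a). As $r\to\infty$, the number of words of weight $R$ is $(1+\eps+o(1))\Lambda|A_0|$.

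Choose independent uniform vectors $a_{i,l}\in\K^R$ for $i\le n_0$ and $l\le m$, and put
\[
 \sigma'(x)=\Bigl(\sum_i(x_ia_{i,l})(x_ia_{i,l})^\tr\Bigr)_{l\le m}\in A_1 .
\]
This map is additive, because squaring is. Let $\sigma'':\F_q^{n_0}\to A_2$ be an independent uniformly random additive map, and set $\sigma=(\sigma',\sigma'')$. Call a word $x$ of weight $R$ \emph{good} if, for every $l$, the $R$ vectors $x_ia_{i,l}$ with $x_i\ne0$ are affinely independent.

For a fixed word $x$ of weight $R$ these vectors are independent and uniform. For $S\in A_1$ let $p(S)$ be the probability that $\sigma'(x)=S$, and let $p'(S)$ be the probability that $\sigma'(x)=S$ and $x$ is good. By Lemma~\ref{lem:uniform}, both $\sum_S|p(S)-1/|A_1||$ and $\sum_S(p(S)-p'(S))$ are $O(m\kappa^{-2})=O(\kappa^{-1/2})$. Call $S$ \emph{typical} if at least half of its $m$ components are invertible and
\[
 \frac{1-\eps/4}{|A_1|}\le p'(S)\le p(S)\le\frac2{|A_1|}.
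\]
A fraction $O(1/\kappa)$ of $\cS$ is singular. So by Markov's inequality, for large $\kappa$, at most $\eps|A_1|/4$ elements of $A_1$ are not typical.

Fix $h\in A_0$ whose $A_1$-component is typical, and let $\cW_h$ be the set of all words of weight $R$ and syndrome $h$. We bound the probabilities of three bad events.

\emph{Event 1: two words of $\cW_h$ have intersecting supports.} Two distinct nonzero words are linearly independent over $\F_2$, so their images under $\sigma''$ are independent and uniform. The expected number of offending pairs is therefore $O(n_0^{2R-1}|A_2|^{-2})=O(1/n_0)$, with constants independent of $r$.

\emph{Event 2: $\cW_h$ has fewer than $\Lambda$ good words.} For large $r$ the expected number of good words in $\cW_h$ lies between $(1+\eps/2)\Lambda$ and $3\Lambda$. Words with disjoint supports behave independently, and the other pairs were counted under Event~1. So the variance is at most $3\Lambda+o(1)$. By Chebyshev's inequality the event has probability at most $12/(\eps^2\Lambda)+o(1)\le\eps/8+o(1)$.

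\emph{Event 3: for some $2\le t\le R$, there are $t$ words of $\cW_h$ with disjoint supports whose union contains a good word meeting each of them.} The expected number of $t$-tuples of words in $\cW_h$ with disjoint supports is at most $(3\Lambda)^t$. Condition on $t$ given words of this kind having syndrome $h$. Then the $m$ components are independent, and Lemma~\ref{lem:mix} applies to at least $m/2$ of them. So the event has probability at most
\[
 \sum_{t=2}^R(3\Lambda)^t\binom{tR}{R}\Bigl(1-\frac1{R!\,\kappa}\Bigr)^{m/2}.
\]
Since $m/\kappa\to\infty$, this is less than $\eps/4$ for large $\kappa$.

Let $\cH$ be the set of $h$ with typical $A_1$-component for which none of the three events occurs. For large $r$ we have $\E|\cH|\ge(1-\eps)|A_0|$. Fix an outcome with $|\cH|\ge(1-\eps)|A_0|$, and let $\cL_h$ be any $\Lambda$ good words of $\cW_h$. Then (a) and (b) hold. Suppose that $x\in\cL_h$ is contained in $Y_{h'}$. Since $x$ is good and Event~3 fails for $h'$, the word $x$ meets only one word of $\cL_{h'}$. It then equals that word, so $h=h'$.
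\end{proof}

The next step removes the factor $\Lambda$. We give each list its own parity check, which tells its $\Lambda$ words apart. Property (c) lets us arrange that the checks belonging to all other lists can be set freely.

\begin{proposition}\label{prop:almost}
Let $0<\eps<1/2$, and fix a residue class modulo $Rs$. There are syndrome maps $\F_q^n\to A$, with $n$ arbitrarily large and $\dim A$ in the given class, such that
\[
 \frac{(n(q-1))^R}{R!}\le(1+\eps)|A|
\]
and the words of weight $R$ have at least $(1-\eps)|A|$ distinct syndromes.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:lists} with $r+\log_2\Lambda$ in the given class, and put $t=|A_0|$. Extend $\cH$ to an index set $\cN$ of size $Rt+1$, and let $Y_h=\emptyset$ for $h\in\cN\setminus\cH$. Let $Q$ be a large power of $q$, and let $B$ be an additive subgroup of $\F_Q$ of index $\Lambda$. Define
\[
 A=A_0\times\Bigl(\F_Q^{\cN}\big/\{(\tau,\dots,\tau):\tau\in B\}\Bigr).
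\]
The new coordinates are the pairs $(i,u)$ with $i\le n_0$ and $u\in\F_Q^t$. Thus $n=n_0Q^t$ and $|A|=\Lambda|A_0|Q^{Rt}$. This gives the stated inequality and the stated residue class.

The symbol $e\in\F_q$ at coordinate $(i,u)$ contributes the syndrome
\[
 \Bigl(\sigma_i(e),\ \bigl(b_{i,h}(e)+\varphi_{i,h}(e)\cdot u\bigr)_{h\in\cN}\Bigr),
\]
where $b_{i,h}:\F_q\to\F_Q$ and $\varphi_{i,h}:\F_q\to\F_Q^t$ are additive maps chosen as follows. Write $b_h(x)=\sum_ib_{i,h}(x_i)$. For $h\in\cH$ the words of $\cL_h$ have disjoint supports, so we can choose the $b_{i,h}$ so that the values $b_h(x)$, $x\in\cL_h$, represent all $\Lambda$ cosets of $B$. For other $h$ take $b_{i,h}=0$. Choose the $\varphi_{i,h}$ independently and uniformly at random, subject to
\[
 \varphi_{i,h}(e)=0\quad\text{if }(i,e)\in Y_h .
\]
For given $i$ and $h$ this restricts at most one value $e$. Every other nonzero symbol is $\F_2$-independent of $e$, so its image is uniform in $\F_Q^t$.

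Fix $h\in\cH$ and $x=\{(i_1,e_1),\dots,(i_R,e_R)\}\in\cL_h$. For $u_1,\dots,u_R\in\F_Q^t$, consider the new word with the symbols $e_\nu$ at the coordinates $(i_\nu,u_\nu)$. Its syndrome is represented by $(h,y)$, where
\[
 y_{h'}=b_{h'}(x)+\sum_{\nu=1}^R\varphi_{i_\nu,h'}(e_\nu)\cdot u_\nu\qquad(h'\in\cN).
\]
In particular $y_h=b_h(x)$. The other $Rt$ entries of $y$ are affine functions of $(u_1,\dots,u_R)$, with a square coefficient matrix. Row $h'$ of this matrix consists of $R$ blocks of length $t$. Block $\nu$ is zero if $(i_\nu,e_\nu)\in Y_{h'}$. All other blocks are independent and uniform; call them free.

By Proposition~\ref{prop:lists}(c), every row has a free block. At most $t$ rows belong to $\cH$, and we can assign them distinct columns in their free blocks. The remaining rows are entirely free, so we can assign them the remaining columns. Hence the determinant is a nonzero polynomial of degree $Rt$ in the free entries. By the Schwartz--Zippel lemma it vanishes with probability at most $Rt/Q$. There are at most $\Lambda t$ listed words, so for large $Q$ we can make all these matrices invertible at once.

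Then $x$ gives every syndrome $(h,y)$ with $y_h=b_h(x)$. In the quotient these are all the syndromes $(h,y)$ with $y_h\in b_h(x)+B$. As $x$ runs through $\cL_h$, we obtain every element of $A$ with first component $h$. Since $|\cH|\ge(1-\eps)|A_0|$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
The lower bound follows from $V_q(n,R)\ge2^r$. For the upper bound, fix $\eps$ and a residue class of $r$ modulo $Rs$. Take $\sigma:\F_q^n\to A$ from Proposition~\ref{prop:almost} for this class. Let $U\subseteq A$ be the set of syndromes not reached by words of weight $R$, so that $|U|\le\eps|A|$. Write $r=\dim A+Rj$. Then $s$ divides $j$, so $\F_q\subseteq\F_{2^j}$. For large $r$ we can choose distinct $\alpha_1,\dots,\alpha_n\in\F_{2^j}$.

Take coordinates $(i,u)$ with $i\le n$ and $u\in\F_{2^j}$. Let the symbol $e$ at $(i,u)$ contribute
\[
 \bigl(\sigma_i(e),\ eu,\ eu\alpha_i,\ \dots,\ eu\alpha_i^{R-1}\bigr)\in A\times\F_{2^j}^R .
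\]
Vandermonde matrices are invertible, so words of weight $R$ reach all of $(A\setminus U)\times\F_{2^j}^R$.

If $U\ne\emptyset$, let $b\ge0$ be the least integer with $2^{Rb}\ge|U|$. For large $j$ we can split $\F_{2^j}^R$ over $\F_2$ as $B_1\oplus\dots\oplus B_R$, with $\dim B_1=j-(R-1)b$ and all other dimensions equal to $j+b$. Each of the $R$ sets
\[
 U\times B_1,\quad\{0\}\times B_2,\quad\dots,\quad\{0\}\times B_R
\]
has at most $2^{j+b}\le2^{j+1}(\eps|A|)^{1/R}$ elements, and their sum is $U\times\F_{2^j}^R$. For each element of each set, add one coordinate at which the symbol $1$ contributes that element. Now every syndrome is reached by a word of weight $R$, and the length is at most
\[
 2^jn+2R\,2^j(\eps|A|)^{1/R}\le\Bigl(\frac{((1+\eps)R!)^{1/R}}{q-1}+2R\eps^{1/R}\Bigr)2^{r/R}.
\]
There are finitely many residue classes and $\eps$ is arbitrary, so the theorem follows.
\end{proof}

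The next section needs only the following consequence. For a word $z\in P^k$ and a set $Z\subseteq[k]=\{1,\dots,k\}$, the \emph{box} $(z,Z)$ is the set of words in $P^k$ that agree with $z$ outside $Z$.

\begin{corollary}\label{cor:boxes}
Let $L\ge2$ and $0<\eps<1$. There are an alphabet $P$ of some size $p$ and, for arbitrarily large $k$, a code $C\subseteq P^k$ such that $|C|\binom kLp^L\le(1+\eps)p^k$, and the boxes $(z,Z)$ with $z\in C$ and $|Z|=L$ cover at least $(1-\eps)p^k$ words.
\end{corollary}

\begin{proof}
Let $p$ be a power of $2$ with $(p/(p-1))^L\le1+\eps/3$. Apply Proposition~\ref{prop:almost} over $P=\F_p$, with radius $L$ and error $\eps/3$, and let $C$ be the kernel. The syndrome map reaches more than half of $A$, so it is onto and $|C|=p^k/|A|$. Both claims follow.
\end{proof}

\section{Codes over an arbitrary alphabet}\label{sec:alphabets}

We view the Hamming graph of length $kn'$ as the $k$-th Cartesian power of the Hamming graph of length $n'$. The only property of the smaller graph that we use is its regularity.

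\begin{proposition}\label{prop:graphs}
For every $R\ge1$ and $\delta>0$ there are $k$ and $d_0$ with the following property. Let $G$ be a finite simple $d$-regular graph with $d\ge d_0$. Then the Cartesian power $G^k$ has a set $\cC$ of vertices such that
\[
 \frac{|\cC|}{|V(G)|^k}\le(1+\delta)\frac{R!}{(kd)^R},
\]
and all but a fraction $\delta$ of the vertices of $G^k$ lie within distance $R$ of $\cC$.
\end{proposition}

The plan is as follows. We label the vertices of $G$ at random and correct a word by moving $R$ of its coordinates to neighbours with prescribed labels. There will be many more labels than neighbours. So few neighbours share a label, but a single attempt usually fails. A box from Corollary~\ref{cor:boxes} with $L=\lambda R$ gives room for $\lambda$ attempts. To avoid waste, the codewords used in the $j$-th attempt must cover mostly words on which the earlier attempts failed. Lemma~\ref{lem:pointers} arranges this.

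We use the following theorem~\cite{ps,kahn}. For every $u\ge2$ and $\gamma>0$ there is $\eta>0$ such that, if a $u$-uniform hypergraph has all degrees at most $D$ and any two vertices lie in at most $\eta D$ common edges, then its edges can be partitioned into at most $(1+\gamma)D$ matchings.

Fix integers $R\ge1$, $\lambda\ge2$ and $k>L=\lambda R$, and a real number $\rho>0$. Put
\[
 \beta=(1-e^{-\rho})^R,\qquad u=\binom{k-L+R}{R},
\]
and write $\ol J=[k]\setminus J$ for $J\subseteq[k]$.

\begin{lemma}\label{lem:pointers}
Let $M\to\infty$, and let $N_1,\dots,N_k$ be independent random subsets of $[M]$ such that
\begin{equation}\label{eq:poisson}
 \Pr(N_a\cap S=\emptyset)=e^{-\rho|S|}+o(1),
\end{equation}
uniformly over sets $S\subseteq[M]$ of any given size. There are a random variable $\xi$, independent of the $N_a$, and sets $D_J\subseteq[M]^{\ol J}$, one for each $(L-R)$-subset $J$ of $[k]$, with the following properties.
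\begin{enumerate}
\item[(a)] $D_J$ is a function of $\xi$ and $(N_a)_{a\in J}$ alone.
\item[(b)] $\sum_J\E|D_J|\le(1+o(1))\binom kLM^{k-L}/(u\beta)$.
\item[(c)] Let $Z\subseteq[k]$ have size $L$, and let $w\in[M]^{\ol Z}$ be uniform and independent of everything else. With probability at least $1-(1-\beta)^\lambda-o(1)$, there are an $R$-set $I\subseteq Z$ and $\pi\in\prod_{a\in I}N_a$ such that $(w,\pi)\in D_{Z\setminus I}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{States and pointers.} A \emph{chain} is a sequence $\bI=(I_1,\dots,I_\lambda)$ of disjoint $R$-subsets of $[k]$. Each $L$-set is the union of $\omega=L!/(R!)^\lambda$ chains. A \emph{state} is a pair $(\bI,w)$, where $\bI$ is a chain with union $Z$ and $w\in[M]^{\ol Z}$. Independently for each pair $(Z,w)$, choose one of the $\omega$ corresponding states uniformly and call it \emph{selected}.

For $j=1,\dots,\lambda$ in turn we shall give every state a \emph{$j$-th pointer} in $[M]^{I_j}$. This pointer \emph{succeeds} if it lies in $\prod_{a\in I_j}N_a$, and \emph{fails} otherwise. A state is \emph{$j$-alive} if it is selected and its first $j-1$ pointers fail. Put
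\[
 \alpha_j=(1-\beta)^{j-1}/\omega,\qquad\Delta_j=\alpha_j^{u-1}M^R .
\]

\emph{Construction of the $j$-th pointers.} A \emph{$j$-frame} $F$ is a chain whose $j$-th entry has been left blank. Let $J$ be the union of its entries. For each of the $u$ sets $I\subseteq\ol J$ of size $R$, let $F[I]$ be the chain obtained by filling the blank with $I$. For $y\in[M]^{\ol J}$, let $y^I$ be the state $(F[I],y|_{\ol J\setminus I})$. Call $y$ \emph{admissible} if all $u$ states $y^I$ are $j$-alive. We identify an admissible $y$ with the set of these states. This defines a $u$-uniform hypergraph. Its degrees are at most $M^R$, and two vertices lie in at most $M^{R-1}$ common edges.

Delete every edge that contains a vertex of degree greater than $(1+\gamma_j)\Delta_j$, where $\gamma_j=o(1)$ is a positive quantity specified below. By the theorem quoted above there is a nonrandom integer $\Delta_j'\ge\Delta_j$, with $\Delta_j'=(1+o(1))\Delta_j$, such that the remaining edges can always be partitioned into $\Delta_j'$ matchings, some possibly empty. Choose the partition by a fixed rule. Let $D_F\subseteq[M]^{\ol J}$ be one of these matchings, with its index chosen uniformly at random. Since $D_F$ is a matching,
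\begin{equation}\label{eq:distance}
 \text{distinct points of $D_F$ differ in more than $R$ coordinates.}
\end{equation}
If a state with chain $F[I]$ equals $y^I$ for some $y\in D_F$, its $j$-th pointer is $y|_I$, and we call this pointer \emph{genuine}. Otherwise its $j$-th pointer is a \emph{spare}, chosen uniformly from $[M]^I$.

Let $\xi$ consist of the selections, the indices of the matchings, and one spare for every state and every $j$. All these choices are independent. Induction on $j$ shows the following.
\begin{itemize}
\item[$(*)$] If the $j$-frame $F$ begins with $I_1,\dots,I_{j-1}$, then $D_F$, and the $j$-aliveness and $j$-th pointers of all states with chains $F[I]$, depend only on $\xi$ and the sets $N_a$ with $a\in I_1\cup\dots\cup I_{j-1}$.
\end{itemize}
Let $D_J$ be the union of the sets $D_F$ over all $j$ and all $j$-frames $F$ with union $J$. Then (a) holds.

\emph{Asymptotic independence.} Fix a $j$-frame $F$ with union $J$, and an $R$-set $I\subseteq\ol J$. Let $y\in[M]^{\ol J}$ be uniform, and obtain $\tilde y$ from $y$ by resampling the coordinates in $I$, independently of everything else. Then $\tilde y^I=y^I$. Consider the $2u-1$ states $y^{I'}$, for all $I'$, and $\tilde y^{I'}$, for $I'\ne I$. We claim that for any $t$ of them,
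\begin{equation}\label{eq:indep}
 \Pr(\text{all $t$ states are $j$-alive})=\alpha_j^t+o(1).
\end{equation}
With probability $1-O(1/M)$ these states belong to distinct pairs $(Z,w)$. So all $t$ are selected with probability $\omega^{-t}+o(1)$. Their chains share the entries $I_1,\dots,I_{j-1}$. Fix $i<j$ and $a\in I_i$. We show that the $i$-th pointers of any two of the states agree at $a$ with probability $O(1/M)$.

Suppose first that the two chains differ. They differ in the $j$-th entry, so their $i$-frames differ too. Condition on everything except the index of the matching for the $i$-frame of the second state, and the $i$-th spare of that state. This determines the first pointer, and also the hypergraph of the second frame. At most $M^{R-1}$ edges through the second state have a prescribed value at $a$, and each is chosen with probability at most $1/\Delta_i'$. So the pointers agree at $a$ with probability at most $M^{R-1}/\Delta_i'+1/M=O(1/M)$.

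Suppose next that the states are $y^{I'}$ and $\tilde y^{I'}$, and put $b=|I\setminus I'|\ge1$. The probability that the states coincide, or that their pointers agree at $a$ with one of them a spare, is $O(1/M)$. If both pointers are genuine, they come from points of the same set $D_{F'}$, where $F'$ is the $i$-frame of $F[I']$. If they also agree at $a$, these two points agree outside $(I\setminus I')\cup(I_i\setminus\{a\})$, a set of $b+R-1$ coordinates. Condition on $y$, $\xi$ and $N_1,\dots,N_k$. This fixes the first point, and by~\eqref{eq:distance} at most $M^{b-1}$ choices remain for the second. But the state $\tilde y^{I'}$ is still uniform among $M^b$ possibilities. So this case also has probability $O(1/M)$.

Now reveal $y$, $\tilde y$ and $\xi$, and then the families $(N_a)_{a\in I_i}$ for $i=1,\dots,j-1$ in order. By $(*)$, the $i$-th pointers of our states and their $i$-aliveness are known before the $i$-th family is revealed. With probability $1-O(1/M)$ these pointers differ from one another at every $a\in I_i$. By~\eqref{eq:poisson} and inclusion--exclusion, boundedly many distinct elements belong to $N_a$ asymptotically independently, each with probability $1-e^{-\rho}+o(1)$. So all $t$ pointers then fail with conditional probability $(1-\beta)^t+o(1)$. Multiplying over $i$ proves~\eqref{eq:indep}.

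\emph{The size of $D_F$.} Let $X=\deg(y^I)/M^R$, with degrees taken before the deletion. Then $X$ is the conditional probability, over the resampling, that $\tilde y$ is admissible. It vanishes unless $y^I$ is $j$-alive. By~\eqref{eq:indep},
\[
 \Pr(y^I\text{ is $j$-alive})=\alpha_j+o(1),\qquad\E X=\alpha_j^u+o(1),\qquad\E X^2=\alpha_j^{2u-1}+o(1).
\]
Expanding the square gives
\[
 \E\bigl[\mathbf 1_{\{y^I\text{ is $j$-alive}\}}\,(X-\alpha_j^{u-1})^2\bigr]=o(1).
\]
This estimate does not involve $\gamma_j$. We can therefore let $\gamma_j$ tend to $0$ so slowly that $\Pr(\deg(y^I)>(1+\gamma_j)\Delta_j)=o(1)$ for all $F$ and $I$. Then $y$ is an undeleted edge with probability $\alpha_j^u+o(1)$, and
\begin{equation}\label{eq:size}
 \E|D_F|=\frac{(\alpha_j^u+o(1))M^{k-L+R}}{\Delta_j'}=(\alpha_j+o(1))M^{k-L}.
\end{equation}
The number of $j$-frames is $\binom kL\omega/u$, and $\sum_j\alpha_j\le1/(\omega\beta)$. This proves (b).

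\emph{Covering.} Fix a chain $\bI$ with union $Z$, and let $F$ be its $j$-frame. Among the $M^{k-L}$ states with chain $\bI$, exactly $|D_F|$ have a genuine $j$-th pointer, and all of these are $j$-alive. By~\eqref{eq:indep} and~\eqref{eq:size}, the probability that $(\bI,w)$ is $j$-alive and its $j$-th pointer is a spare is therefore $o(1)$.

By $(*)$ and~\eqref{eq:indep}, the probability that $(\bI,w)$ is $j$-alive and its $j$-th pointer succeeds is $\alpha_j\beta+o(1)$. As $j$ varies and $\bI$ runs over the $\omega$ chains with union $Z$, these events are disjoint. So with probability
\[
 \sum_{j=1}^\lambda\omega\alpha_j\beta+o(1)=1-(1-\beta)^\lambda+o(1),
\]
some genuine $j$-th pointer $\pi$ of some state $(\bI,w)$ succeeds. Then $I=I_j$ and $\pi$ satisfy (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graphs}]
Let $\eps>0$ be small in terms of $\delta$. Choose $\rho$ so small that $\rho^R\le(1+\eps)\beta$. Then choose $\lambda\ge2$ with $(1-\beta)^\lambda\le\eps$, and put $L=\lambda R$. Take $C\subseteq P^k$ from Corollary~\ref{cor:boxes}, with $k>L$ so large that $k^R/R!\le(1+\eps)u$. Put $M=\lceil d/(\rho p)\rceil$. All limits below are taken as $d\to\infty$.

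For each $a\in[k]$ and each vertex $v$ of $G$, choose labels $f_a(v)\in P$ and $g_a(v)\in[M]$, all independent and uniform. For $x\in V(G)^k$ and $z\in P^k$ put
\[
 N_a(x,z)=\{g_a(v):v\text{ is adjacent to }x_a\text{ and }f_a(v)=z_a\}.
\]
For fixed $x$ and $z$, these $k$ sets are independent of each other and of the labels $f_a(x_a),g_a(x_a)$. Their law depends only on $d$, $p$ and $M$. It satisfies~\eqref{eq:poisson}, since $N_a(x,z)$ misses $S$ with probability $(1-|S|/(pM))^d$. Apply Lemma~\ref{lem:pointers} to this law, with $\xi$ independent of the labels. Let $D_J(x,z)$ be the set $D_J$ computed from $\xi$ and $(N_a(x,z))_{a\in J}$. Define $\cC$ to be the set of all $c\in V(G)^k$ such that, for some $z\in C$ and some $(L-R)$-set $J$,
\begin{equation}\label{eq:code}
 f_a(c_a)=z_a\ \text{ for all }a\notin J,\qquad\bigl(g_a(c_a)\bigr)_{a\notin J}\in D_J(c,z).
\end{equation}

Fix $c$. The $k-L+R$ pairs of labels in~\eqref{eq:code} are uniform and independent of $D_J(c,z)$. By Lemma~\ref{lem:pointers}(b), Corollary~\ref{cor:boxes} and the inequality $pM\ge d/\rho$,
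\[
 \Pr(c\in\cC)\le\frac{|C|\sum_J\E|D_J|}{(pM)^{k-L+R}}
 \le\frac{1+\eps+o(1)}{u\beta(pM)^R}
 \le\bigl((1+\eps)^3+o(1)\bigr)\frac{R!}{(kd)^R}.
\]

Next fix $x$. With probability at least $1-\eps$, the word $(f_a(x_a))_{a\in[k]}$ lies in a box $(z,Z)$ with $z\in C$ and $|Z|=L$. Condition on this word and fix one such box. The vector $w=(g_a(x_a))_{a\notin Z}$, the sets $N_a(x,z)$ and $\xi$ still have the joint law required in Lemma~\ref{lem:pointers}(c). So, except with probability $\eps+o(1)$, there are an $R$-set $I\subseteq Z$ and $\pi\in\prod_{a\in I}N_a(x,z)$ with $(w,\pi)\in D_J(x,z)$, where $J=Z\setminus I$. For each $a\in I$, replace $x_a$ by a neighbour $v$ with $f_a(v)=z_a$ and $g_a(v)=\pi_a$. Call the result $c$. It agrees with $x$ on $J$, so $D_J(c,z)=D_J(x,z)$ and~\eqref{eq:code} holds. Thus $c\in\cC$, and $c$ is at distance $R$ from $x$.

For large $d$, the expected proportion of vertices in $\cC$ is at most $(1+\eps)^4R!/(kd)^R$, and the expected proportion of uncovered vertices is at most $3\eps$. By Markov's inequality, one of the two conclusions fails with probability at most $(1+\eps)^4/(1+\delta)+3\eps/\delta$. This is less than $1$ for small $\eps$.
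\end{proof}

\section{Covering density}\label{sec:density}

It remains to cover the words missed in Proposition~\ref{prop:graphs}. A small proportion of additional coordinates is enough for this.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n\ge R$ define
\[
 \nu(n)=\sup_{q\ge2}\frac{K_q(n,R)}{q^n}\cdot\frac{(n(q-1))^R}{R!}.
\]
This is finite, because $K_q(n,R)\le q^{n-R}$ gives $\nu(n)\le n^R$. Uniformly in $q$ we have $V_q(n,R)=(1+O(1/n))(n(q-1))^R/R!$. In view of the sphere bound, it suffices to prove $\limsup\nu(n)\le1$.

Fix $0<\theta<1/2$, and take $k$ and $d_0$ from Proposition~\ref{prop:graphs} with $\delta=\theta^{R+1}$. Write $n=n_1+n_2$, where $n_1=k\lfloor(1-\theta)n/k\rfloor$. Let $n$ be so large that $n_1/k\ge d_0$ and $R\le n_2<n$. For any $q\ge2$, the Hamming graph $G$ on $\Z_q^{n_1/k}$ is regular of degree $d=(q-1)n_1/k\ge d_0$, and $G^k$ is the Hamming graph on $\Z_q^{n_1}$. So there is a set $\cC\subseteq\Z_q^{n_1}$ with
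\[
 |\cC|\le(1+\delta)\frac{R!\,q^{n_1}}{(n_1(q-1))^R}
\]
such that the set $U$ of words at distance more than $R$ from $\cC$ has $|U|\le\delta q^{n_1}$. Let $\cC'\subseteq\Z_q^{n_2}$ be a smallest code of covering radius at most $R$. Then
\[
 (\cC\times\Z_q^{n_2})\cup(U\times\cC')
\]
has covering radius at most $R$. Counting its words and using $n_2\ge\theta n$, we get
\[
 \nu(n)\le(1+\delta)\Bigl(\frac n{n_1}\Bigr)^R+\delta\Bigl(\frac n{n_2}\Bigr)^R\nu(n_2)
 \le\frac{1+\delta+o(1)}{(1-\theta)^R}+\theta\,\nu(n_2).
\]
Since $\theta<1$ and $n_2<n$, induction shows that $\nu$ is bounded. Since $n_2\to\infty$, we may then take upper limits and obtain
\[
 \limsup_{n\to\infty}\nu(n)\le\frac{1+\theta^{R+1}}{(1-\theta)^{R+1}}.
\]
Letting $\theta\to0$ completes the proof.
\end{proof}

\section{Concluding remarks}

\begin{enumerate}
\item The proofs are probabilistic, and the lengths they require are enormous. They give no useful rate of convergence and do not improve the bounds of~\cite{maharaj,dmpw} at practical lengths. An explicit quaternary family of radius $2$ with limiting density below $9/8$ would still be of interest.
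\item We do not know whether $\F_q$-linear codes can have density $1+o(1)$ when $q>2$ and $R\ge2$. Our codes are only additive for two reasons. The map $\sigma'$ involves squaring, and the maps $\varphi_{i,h}$ must be able to vanish on one nonzero symbol without vanishing on the others.
\item The constructions do not control the minimum distance. Unlike the Preparata codes, our codes are not claimed to be quasi-perfect, and they do not settle whether the Hamming bound for codes correcting $R$ errors is asymptotically exact.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{albert} A.~A. Albert, Symmetric and alternate matrices in an arbitrary field,~I, \emph{Trans. Amer. Math. Soc.} 43 (1938), 386--436.

\bibitem{ams} N.~Alon, A.~Moitra and B.~Sudakov, Nearly complete graphs decomposable into large induced matchings and their applications, \emph{J. Eur. Math. Soc.} 15 (2013), 1575--1596.

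\bibitem{chll} G.~Cohen, I.~Honkala, S.~Litsyn and A.~Lobstein, \emph{Covering Codes}, North-Holland, Amsterdam, 1997.

\bibitem{davydov} A.~A. Davydov, Construction of linear covering codes, \emph{Problems Inform. Transmission} 26 (1990), 317--331.

\bibitem{dgmp} A.~A. Davydov, M.~Giulietti, S.~Marcugini and F.~Pambianco, Linear nonbinary covering codes and saturating sets in projective spaces, \emph{Adv. Math. Commun.} 5 (2011), 119--147.

\bibitem{dmpw} A.~A. Davydov, S.~Marcugini, F.~Pambianco and S.~Wu, Further results on binary linear covering codes and saturating sets in projective spaces, arXiv:2609.16078 (2026).

\bibitem{ellis} R.~B. Ellis, Density of normal binary covering codes, arXiv:math/0409171 (2004).

\bibitem{green} B.~Green, \emph{100 open problems}, manuscript, \url{https://people.maths.ox.ac.uk/greenbj/papers/open-problems.pdf}.

\bibitem{kp} G.~A. Kabatiansky and V.~I. Panchenko, Unit sphere packings and coverings of the Hamming space, \emph{Problems Inform. Transmission} 24 (1988), 261--272.

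\bibitem{kahn} J.~Kahn, Asymptotically good list-colorings, \emph{J. Combin. Theory Ser. A} 73 (1996), 1--59.

\bibitem{ksv} M.~Krivelevich, B.~Sudakov and V.~H. Vu, Covering codes with improved density, \emph{IEEE Trans. Inform. Theory} 49 (2003), 1812--1815.

\bibitem{maharaj} T.~Maharaj, Quaternary Preparata codes are quasi-perfect covering codes in the Hamming metric, arXiv:2610.03760 (2026).

\bibitem{ps} N.~Pippenger and J.~Spencer, Asymptotic behavior of the chromatic index for hypergraphs, \emph{J. Combin. Theory Ser. A} 51 (1989), 24--42.

\bibitem{struik} R.~Struik, \emph{Covering Codes}, Ph.D. thesis, Eindhoven University of Technology, 1994.

\bibitem{wu} S.~Wu, Covering 1024 syndromes with 50 columns, arXiv:2608.27494 (2026).

\end{thebibliography}

\end{document}
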